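\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage{hyperref}

\declaretheorem[name=Theorem,within=section]{theorem}
\declaretheorem[name=Corollary,sibling=theorem]{corollary}
\declaretheorem[name=Lemma,sibling=theorem]{lemma}
\declaretheorem[name=Proposition,sibling=theorem]{proposition}
\declaretheorem[name=Claim,sibling=theorem]{claim}
\declaretheorem[name=Definition,sibling=theorem,style=definition]{definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\upharpoonright}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcQ}{\mathcal{Q}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\BPi}{\mathbf{\Pi}}
\newcommand{\BSigma}{\mathbf{\Sigma}}

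\begin{document}
\title[Classification by TSI Polish groups]{A dichotomy for classification by TSI Polish groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We isolate a local property of Polish group actions, \emph{shearing}, and prove that it is a complete obstruction to classification by TSI Polish groups. If the orbit equivalence relation of a Polish $G$-space is Borel, then either it is Borel reducible to a free action of a TSI Polish group or the space contains a sheared action, and not both. This is the TSI counterpart of Hjorth's dichotomy for turbulence. We also show that there is no such dichotomy for the non-Archimedean TSI Polish groups: there is a Borel orbit equivalence relation which they do not classify, although neither Baire category nor measure can detect this. As a consequence, an equivalence relation can be classifiable by a TSI group and by a non-Archimedean group without being classifiable by a group which is both.
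\end{abstract}

\maketitle

\section{Introduction}

Hjorth's theory of turbulence has two halves. The first says that a turbulent action cannot be classified by countable structures \cite{Hjo00}. The second says that turbulence is the only obstruction. That is, if the orbit equivalence relation $E^G_X$ of a Polish $G$-space $X$ is Borel and is not classifiable by countable structures, then some turbulent Polish $G$-space admits a continuous $G$-embedding into $X$ \cite{Hjo02}. In this paper we prove both halves for classification by TSI Polish groups, and we show that the second half must fail for the non-Archimedean TSI Polish groups.

A Polish group is \textbf{TSI} if its topology is given by a two-sided invariant metric, or equivalently if the identity has a basis of conjugation-invariant neighborhoods. It is \textbf{non-Archimedean} if the identity has a basis of open subgroups. An equivalence relation $E$ is \textbf{classifiable} by a Polish group $H$ if $E\le_B E^H_Z$ for some Polish $H$-space $Z$, where $\le_B$ denotes Borel reducibility. It is \textbf{generically $F$-ergodic} if every Baire-measurable homomorphism from $E$ to $F$ sends a comeager set into one class. A \textbf{$G$-embedding} is an equivariant injection.

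The general problem of finding dynamical obstructions to classification by a given class of groups was considered by Lupini and Panagiotopoulos \cite{LP18}. Allison \cite{All20} proved that generic $E_\infty$-ergodicity implies generic ergodicity with respect to all actions of non-Archimedean TSI groups. Allison and Panagiotopoulos \cite{AP21} found a global condition, \emph{generic unbalancedness}, which implies generic ergodicity with respect to all TSI actions, and later extended it to a transfinite hierarchy \cite{AP24}. These are sufficient conditions for non-classifiability. The introduction of \cite{All20} points to three things that were missing: a local property in the manner of turbulence, a converse for unbalancedness, and a dichotomy like that of \cite{Hjo02} for the non-Archimedean TSI groups.

\subsection{Classification by TSI actions}

The following property says that some group element turns small motions into large ones, and that this remains visible in arbitrarily small open sets. The letters $V$ and $W$ denote open neighborhoods of the identity of $G$.

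\begin{definition}\label{def:shear}
Let $Y$ be a Polish $G$-space. An element $g\in G$ \textbf{shears} a nonempty open set $O\subseteq Y$ \textbf{from $W$ out of $V$} if for every nonempty open $O'\subseteq O$ there are $w\in W$ and a nonempty open $O''\subseteq O'\cap w^{-1}O'$ such that
\[ gwx\notin Vgx\quad\text{for all }x\in O''. \]
We say that $Y$ is \textbf{sheared} if there are $V$ and a nonempty open $U_0\subseteq Y$ such that for every $W$ and every nonempty open $U\subseteq U_0$, some $g\in G$ shears some nonempty open $O\subseteq U\cap g^{-1}U$ from $W$ out of $V$.
\end{definition}

For a free action the displayed condition is just $gwg^{-1}\notin V$.

\begin{restatable*}{theorem}{obstructionthm}\label{th:obstruction}
Let $Y$ be a sheared Polish $G$-space and let $C\subseteq Y$ be comeager. Then $E^G_Y\res C$ has no Baire-measurable reduction to an orbit equivalence relation of a TSI Polish group.
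\end{restatable*}

Our main result is the converse. As in Hjorth's theorem, the acting group is arbitrary.

\begin{restatable*}{theorem}{dichotomythm}\label{th:dichotomy}
Let $G$ be a Polish group and $X$ a Polish $G$-space such that $E^G_X$ is Borel. Then exactly one of the following holds:
\begin{enumerate}
\item $E^G_X$ is classifiable by a TSI Polish group;
\item some sheared Polish $G$-space admits a continuous $G$-embedding into $X$.
\end{enumerate}
In case (1), $E^G_X$ is Borel reducible to the orbit equivalence relation of a free continuous action of a TSI Polish group.
\end{restatable*}

Shearing cannot be replaced here by unbalancedness, or by any other condition that gives meager orbits and generic ergodicity with respect to TSI actions. So the converse asked about in \cite{All20} is false.

\begin{restatable*}{corollary}{unbalancedcor}\label{cor:unbalanced}
There is a Borel orbit equivalence relation $E$ which is not classifiable by a TSI Polish group, such that every generically $E_0$-ergodic equivalence relation is generically $E$-ergodic. In particular, the orbit equivalence relation of a generically unbalanced action is never Borel reducible to $E$.
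\end{restatable*}

The dichotomy also produces classifications where no TSI group is apparent. Shani \cite{Sha19} introduced the relation $E_\Pi$ on the set of $x\in(2^\omega)^{\omega\times\omega}$ such that $x(n,i)$ is computable from $x(n+1,j)$ for all $n,i,j$. Two points are equivalent when for each $n$ their $n$th rows enumerate the same set. He proved that $E_\infty^\omega<_B E_\Pi<_B{=^+}$, where $=^+$ is equality of countable sets of reals.

\begin{restatable*}{corollary}{shanicor}\label{cor:shani}
The relation $E_\Pi$ is classifiable by a TSI Polish group.
\end{restatable*}

\subsection{Classification by non-Archimedean TSI actions}

For the class studied in \cite{All20} the answer is different.

\begin{restatable*}{theorem}{nodichotomythm}\label{th:nodichotomy}
There is a Polish $S_\infty^\omega$-space $X$ whose orbit equivalence relation $E$ is Borel reducible to $=^+$ and has the following properties.
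\begin{enumerate}
\item $E$ is not classifiable by any non-Archimedean TSI Polish group.
\item For every Polish space $Y$ and Baire-measurable $\pi:Y\to X$ there is an invariant Borel set $X'\subseteq X$ such that $\pi^{-1}[X']$ is comeager and $E\res X'\le_B E_0^\omega$.
\item For every Borel probability measure on $X$ there is an invariant conull Borel set $X'\subseteq X$ such that $E\res X'\le_B E_0^\omega$.
\end{enumerate}
\end{restatable*}

By (2), every orbit equivalence relation which is Borel reducible to $E$ is classified on a comeager set by a non-Archimedean abelian group. Hence no condition which, like turbulence, rules out classification on comeager sets can be the second alternative in a dichotomy for the non-Archimedean TSI groups. Combining the three theorems gives the following.

\begin{restatable*}{corollary}{intersectioncor}\label{cor:intersection}
There is a Borel orbit equivalence relation which is classifiable by a non-Archimedean Polish group and by a TSI Polish group, but not by a non-Archimedean TSI Polish group.
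\end{restatable*}

\subsection{Constructing the Group}

Most of the work in Theorem \ref{th:dichotomy} goes into building a TSI group from the absence of shearing. We first construct pseudometrics on the orbits which are invariant in an approximate, piecewise sense. We then dominate such a pseudometric by a conjugation-invariant norm on a free group. To make the group separable, pairs of points from different orbits must be declared close. An induction on planar diagrams shows that this can be done without collapsing the norm.

Several ingredients have earlier sources. The first step adapts the chain argument of Birkhoff and Kakutani, and the norm is a variant of Graev's \cite{Gra48}. Allison \cite{All23} classified treeable countable Borel equivalence relations by abelian groups, using a cocycle into a free Banach space and the closed sets which it defines. Our final reduction follows that pattern. Greb\'ik \cite{Gre21} used approximately invariant pseudometrics to study actions of a given TSI group. Chen \cite{Che25} realized abstract Borel groupoids by actions of general Polish groups. The proof of Theorem \ref{th:obstruction} uses Hjorth's orbit continuity argument \cite{Hjo00}. Finally, the two layers of Borel covers in the proof of the dichotomy are similar to those in the dichotomies for essential countability and $\sigma$-lacunarity of Hjorth \cite{Hjo05} and Miller \cite{Mil22}.

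\subsection{Structure of the Paper}

Section 2 fixes notation and lists the standard facts we need. In Section 3 we construct the pseudometrics, and in Section 4 the group and the reduction. In Section 5 we define and analyze the space of Theorem \ref{th:nodichotomy}. In Section 6 we prove the results stated above.

\section{Category inside orbits}

Let $G$ be a Polish group, $D\le G$ a countable dense subgroup, and $X$ a Polish $G$-space, and write $E=E^G_X$. The phrase ``for generic $x$'' and the quantifier $\forall^*x$ mean ``for comeagerly many $x$''. We use the Kuratowski--Ulam theorem, and the closure of the Borel sets under category quantifiers, without comment. General references are \cite{Kec95,BK96,Gao09}.

\subsection{The orbit metric}

Let $|g|$ be the distance from $g$ to the identity in a compatible left-invariant metric, and let $V_r=\{g\mid |g|<r\}$. Put
\[ \rho(x,y)=\inf\{|g|\mid gx=y\}, \]
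which is $\infty$ for points in different orbits. On the orbit of $x$, this is a metric which induces the Polish topology of $G/G_x$. Category in an orbit refers to this topology, and corresponds to category in $G$ under the continuous open map $g\mapsto gx$. If $E$ is Borel then $\rho$ is Borel, by \cite[7.1.2]{BK96}.

A set is \textbf{thin} if it is meager in every orbit. A Borel set is \textbf{full} if its complement is thin. If a Borel set $A$ is nonmeager in every orbit, then large-section uniformization \cite[18.6]{Kec95} gives a Borel map $r:X\to A$ with $r(x)\mathrel{E}x$ for all $x$.

Recall the Vaught transforms $A^{*V}=\{x\mid\forall^*g\in V\ gx\in A\}$ and $A^{\Delta V}=X\setminus(X\setminus A)^{*V}$. For Borel $A$, let
\[ A^\circ=\bigcup_{n\ge1}A^{*V_{1/n}}=\bigcup_{n\ge1}\big(A^{*V_{2/n}}\big)^{\Delta V_{1/n}}. \]
In each orbit this is the largest $\rho$-open set in which $A$ is comeager. Thus $A^\circ$ is Borel and differs from $A$ by a thin set.

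\begin{proposition}[Becker--Kechris, Hjorth]\label{pr:topology}
Given countably many Borel sets $A_n\subseteq X$, there is a finer Polish topology on $X$ in which the action is continuous and all the sets $A_n^{\Delta V}$, for $V\subseteq G$ open, are open. Hence the sets $A_n^\circ$ can be made open as well. Also, every Borel action of $G$ on a standard Borel space is continuous for some compatible Polish topology.
\end{proposition}

\begin{proof}
See \cite[4.3.3]{Gao09} and \cite[5.2.1]{BK96}.
\end{proof}

\subsection{Effective descriptive set theory}

We use the following standard facts about recursively presented Polish spaces, together with their relativizations. See \cite{Kec73} for the first, \cite{HMS88} for the second, and \cite{Mos09,Gao09} for the rest and for background.
\begin{enumerate}
\item[(E1)] The classes $\Sigma^1_1$ and $\Pi^1_1$ are closed under category quantifiers.
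\item[(E2)] If a property of sets is $\Pi^1_1$-on-$\Sigma^1_1$, then every $\Sigma^1_1$ set with the property is contained in a $\Delta^1_1$ set with the property. The union of all $\Delta^1_1$ sets with the property is $\Pi^1_1$, uniformly in integer parameters.
\item[(E3)] The set $X_{\mathrm{low}}=\{x\in X\mid\omega_1^x=\omega_1^{\mathrm{CK}}\}$ is $\Sigma^1_1$, is closed under $\Delta^1_1$ maps, and meets every nonempty $\Sigma^1_1$ set. Its $\Sigma^1_1$ subsets form a basis for a Polish topology, the Gandy--Harrington topology, which refines the original one. In particular these subsets are Borel.
\item[(E4)] There is a recursive map $\alpha\mapsto T_\alpha$ from $2^\omega$ to trees on $\omega$ such that each $T_\alpha$ has an infinite branch but has no $\Delta^1_1(\alpha)$ infinite branch.
\end{enumerate}
We refer to the boldface form of the first sentence of (E2) as \emph{reflection} \cite[35.10]{Kec95}.

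\section{Locally invariant pseudometrics}

In this section and the next, $E=E^G_X$ is Borel. For $P,Q\subseteq E$ we write $P^{-1}$ for the converse of $P$, and
\[ PQ=\{(x,z)\mid\exists y\ (x,y)\in P\text{ and }(y,z)\in Q\}. \]

\begin{definition}
A Borel set $A\subseteq X$ is \textbf{$\eps$-steady} if for some $\delta>0$, the relation $E\res A$ is a countable union of Borel sets $P$ such that
\[ (x,y),(x',y')\in P\ \text{ and }\ \rho(x,x')<\delta\quad\Longrightarrow\quad\rho(y,y')<\eps. \]
We say that $X$ is \textbf{$\sigma$-steady} if for every $\eps>0$ some countable union of $\eps$-steady sets is full.
\end{definition}

This will be the first alternative of the dichotomy. Our goal in this section is to improve it to the following.

\begin{definition}
Let $d:E\to[0,1]$ be a Borel function which is a pseudometric on each class. A set $P\subseteq E$ is \textbf{$\eta$-isometric} if $|d(x,x')-d(y,y')|\le\eta$ whenever $(x,y),(x',y')\in P$ and $x\mathrel{E}x'$. We call $d$ a \textbf{locally invariant pseudometric} if for every $\eta>0$, $E$ is a countable union of $\eta$-isometric Borel sets.
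\end{definition}

\subsection{Scales}

A \textbf{scale} on $E$ consists of reflexive symmetric Borel relations $U_n\subseteq E$ and countable Borel covers $\mcP_n$ of $E$, for $n\in\omega$, such that
\[ U_{n+1}^3\subseteq U_n\qquad\text{and}\qquad P^{-1}U_{n+1}P\cup PU_{n+1}P^{-1}\subseteq U_n\quad\text{for all }P\in\mcP_n. \]

\begin{lemma}\label{lm:scale}
Suppose that $X$ is $\sigma$-steady. Let $A$ be an $\eps$-steady set which is nonmeager in every orbit that it meets. Then there is a scale on $E$ such that $\rho(x,y)<3\eps$ whenever $x,y\in A$ and $(x,y)\in U_0$.
\end{lemma}

\begin{proof}
The orbits which miss $A$ form a Borel set, on which we let every $U_n$ be $E$. So assume that $A$ meets every orbit.

We define Borel sets $A=A_0\supseteq A_1\supseteq\cdots$, each nonmeager in every orbit, and invariant Borel functions $\eps_n:X\to(0,\infty)$ with countable range, starting with $\eps_0=\eps$. We require that $E\res A_n$ be a countable union of Borel sets $P$ such that
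\begin{equation}\label{eq:steady}
(x,y),(x',y')\in P\ \text{ and }\ \rho(x,x')<3\eps_{n+1}(x)\quad\Longrightarrow\quad\rho(y,y')<\eps_n(x).
\end{equation}
Let $3\eps_1$ be the constant $\delta$ of $A$. Given $A_{n-1}$ and $\eps_n$, fix for each value $e$ of $\eps_n$ a sequence of $e$-steady sets with full union. In an orbit where $\eps_n=e$, take the first of these sets whose intersection with $A_{n-1}$ is nonmeager. There, let $A_n$ be this intersection and let $3\eps_{n+1}$ be the constant $\delta$ of the chosen set.

Choose Borel maps $r_n:X\to A_n$ with $r_n(x)\mathrel{E}x$, where $r_0$ is the identity on $A$, and put $\rho_n(x,y)=\rho(r_n(x),r_n(y))$. Pulling back \eqref{eq:steady} along $(x,y)\mapsto(r_{n+1}(x),r_n(y))$ gives a countable Borel partition $\mcP_n'$ of $E$ such that for $(x,y),(x',y')$ in the same piece,
\begin{equation}\label{eq:steady2}
\rho_{n+1}(x,x')<3\eps_{n+1}(x)\quad\Longrightarrow\quad\rho_n(y,y')<\eps_n(x).
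\end{equation}
Let $\kappa_n(x)$ be the piece of $\mcP'_n$ which contains $(x,x)$, and define
\[ U_n=\{(x,x')\in E\mid\rho_n(x,x')<3\eps_n(x)\text{ and }\kappa_j(x)=\kappa_j(x')\text{ for all }j<n\}. \]
By \eqref{eq:steady2} we have $\rho_n<\eps_n$ on $U_{n+1}$, so $U_{n+1}^3\subseteq U_n$. Refine $\mcP'_n$ so that the piece of $(x,y)$ determines $\kappa_j(y)$ for $j<n$. Then \eqref{eq:steady2} gives $P^{-1}U_{n+1}P\subseteq U_n$ for every piece $P$. Let $\mcP_n$ consist of the sets $P\cap Q^{-1}$, where $P$ and $Q$ are pieces.
\end{proof}

\subsection{From a scale to a pseudometric}

Fix a scale on $E$. An \emph{$n$-ball} is a set $U_n\{p\}U_n$ with $p\in E$. A countable family of Borel subsets of $E$ is a \textbf{uniform cover} if for some $n$, every $n$-ball is contained in one of its members.

\begin{lemma}\label{lm:cover}
Let $\mcC$ be a uniform cover with $U_l\in\mcC$. Then there are $m>l$ and a uniform cover $\mcC'$ with $U_m\in\mcC'$ such that $C^{-1}U_mC\subseteq U_l$ for all $C\in\mcC'$, and the product of any two members of $\mcC'$ is contained in a member of $\mcC$.
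\end{lemma}

\begin{proof}
Choose $n\ge l$ such that every $n$-ball lies in a member of $\mcC$. Put $m=n+4$ and $U=U_m$. For $P\in\mcP_{n+1}$, the analytic set $Q=UPU$ satisfies
\begin{equation}\label{eq:Q}
Q^{-1}U^2Q\cup QU^2Q^{-1}\subseteq U_n,
\end{equation}
because $U^4\subseteq U_{n+2}$ and $UU_{n+1}U\subseteq U_n$. By reflection, enlarge these sets to Borel sets $Q_1,Q_2,\ldots\subseteq E$ which satisfy \eqref{eq:Q}. Let $Q_0=U$, which also satisfies \eqref{eq:Q}.

Let $B$ be an $m$-ball. Then $B\subseteq Q_j$ for some $j$. By \eqref{eq:Q}, each of the sets $Q_iB$ and $BQ_i$ is contained in the $n$-ball around any one of its elements, and hence in a member of $\mcC$. For $j\in\omega$ and a sequence $\sigma=(C_i,C_i')_{i\le j}$ of members of $\mcC$, put
\[ Z_{j,\sigma}=\{q\in Q_j\mid Q_i\{q\}\subseteq C_i\text{ and }\{q\}Q_i\subseteq C_i'\text{ for all }i\le j\}. \]
These are countably many coanalytic sets, and we have just seen that every $m$-ball lies in one of them.

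If $j\le j'$, then $Z_{j,\sigma}Z_{j',\sigma'}\subseteq Q_jZ_{j',\sigma'}$, which lies in a member of $\mcC$ listed in $\sigma'$. The case $j>j'$ is symmetric. Taking $i=0$ shows that $UZ_{j,\sigma}$ and $Z_{j,\sigma}U$ lie in members of $\mcC$, and $U^2\subseteq U_l\in\mcC$. Also $Z_{j,\sigma}^{-1}UZ_{j,\sigma}\subseteq U_l$ by \eqref{eq:Q}.

It remains to shrink these sets to Borel sets. The coanalytic sets $\{p\in E\mid U\{p\}U\subseteq Z_{j,\sigma}\}$ cover $E$. By Novikov's separation theorem \cite[28.5]{Kec95} they have Borel subsets $B_{j,\sigma}$ which still cover $E$. By Lusin's separation theorem there is a Borel set between $UB_{j,\sigma}U$ and $Z_{j,\sigma}$. Let $\mcC'$ consist of these Borel sets and $U$.
\end{proof}

\begin{proposition}\label{pr:metric}
For every scale on $E$ there is a locally invariant pseudometric $d$ such that $d(x,y)<1$ implies $(x,y)\in U_0$.
\end{proposition}

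\begin{proof}
Start with $\mcC_0=\{E,U_0\}$ and apply Lemma \ref{lm:cover} twice at each step. After passing to a subsequence of $(U_n)$ which begins with $U_0$, we obtain countable Borel covers $\mcC_k$ of $E$ such that:
\begin{enumerate}
\item[(a)] $U_k\in\mcC_k$;
\item[(b)] every product of at most three members of $\mcC_{k+1}$ lies in a member of $\mcC_k$;
\item[(c)] $C^{-1}U_{k+1}C\subseteq U_k$ for all $C\in\mcC_{k+1}$.
\end{enumerate}
It follows that
\begin{enumerate}
\item[(d)] if $C_i\in\mcC_{k_i}$ and $\sum_{i=1}^n2^{-k_i}<2^{-k}$, then $C_1\cdots C_n$ lies in a member of $\mcC_k$.
\end{enumerate}
Indeed, the empty product is the diagonal. A nonempty product splits into an initial part, a single factor, and a final part, where each outer part has weight less than $2^{-k-1}$. So (d) follows from (b) by induction on $n$.

A \emph{derivation} is a finite tree built by the following rules. It has a conclusion in $E$ and a cost.
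\begin{enumerate}
\item[(R1)] The pair $(x,x)$ is derived at cost $0$.
\item[(R2)] From $(x,y)$ at cost $r$ and $(y,z)$ at cost $s$, derive $(x,z)$ at cost $r+s$.
\item[(R3)] If $(x,y)$ and $(x',y')$ lie in a common member of $\mcC_{2j}$, then from $(x,x')$ at cost $r$ derive $(y,y')$ at cost $r+2^{-j}$.
\end{enumerate}

\begin{claim}
The conclusion of a derivation of cost less than $2^{-k}$ lies in $U_{2k}$.
\end{claim}

\begin{proof}
We use induction on the size of the derivation. Cost $0$ yields only diagonal pairs, so by increasing $k$ we may assume that the cost is at least $2^{-k-1}$. Take a minimal subderivation of cost at least $2^{-k-1}$, with conclusion $(x,x')$. The premises of its last rule lie in $U_{2k+2}$ by induction. If that rule is (R3), then $j\ge k+1$. So $(x,x')\in U_{2k+1}$ in either case.

Now follow the path from this subderivation to the final conclusion $(y,y')$. The steps along the path add costs $s_i$ with $\sum_i s_i<2^{-k-1}$. Steps with $s_i=0$ do not change the pair, and we ignore them. Choose $j_i\ge k+1$ with $2^{-j_i}\le2s_i$ as follows. For (R3), let $2^{-j_i}=s_i$. For (R2), let $2^{-j_i-1}\le s_i<2^{-j_i}$, so that the other premise lies in $U_{2j_i}$ by induction. In both cases, if the step passes from $(z,z')$ to $(w,w')$, then $(z,w)$ and $(z',w')$ lie in a common member of $\mcC_{2j_i}$. For (R2) this member is $U_{2j_i}$. Since
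\[ \sum_i2^{-2j_i}\le2^{-k-1}\sum_i2s_i<2^{-2k-1}, \]
(d) gives $C\in\mcC_{2k+1}$ containing both $(x,y)$ and $(x',y')$. Thus $(y,y')\in C^{-1}U_{2k+1}C\subseteq U_{2k}$.
\end{proof}

The set of derivable pairs is only analytic, so we enlarge it. For $S\subseteq E\times\mathbb{Q}^{\ge0}$, let $\mathrm{cl}(S)$ be the closure of $S$ under the three rules. Call $S$ \emph{safe} if $p\in U_0$ whenever $(p,r)\in\mathrm{cl}(S)$ and $r<1$. Safety is $\BPi^1_1$-on-$\BSigma^1_1$, the empty set is safe by the claim, and the closure of a safe analytic set is safe and analytic. By reflection there are safe Borel sets $S_n$ with $\mathrm{cl}(S_n)\subseteq S_{n+1}$. Their union $S$ is Borel, safe, and closed under the rules. Put
\[ d_0(p)=\min\big(1,\inf\{r\mid(p,r)\in S\}\big),\qquad d(x,y)=\max\big(d_0(x,y),d_0(y,x)\big). \]
Then $d$ is a Borel pseudometric by (R1) and (R2), and $\{d<1\}\subseteq U_0$. By (R3), the set $C_1\cap C_2^{-1}$ is $2^{-j}$-isometric for all $C_1,C_2\in\mcC_{2j}$.
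\end{proof}

\section{Cocycles into TSI Polish groups}

A \textbf{cocycle} is a map $c$ from an equivalence relation to a group such that $c(x,y)c(y,z)=c(x,z)$. The main result of this section is the following.

\begin{theorem}\label{th:cocycle}
Let $d$ be a locally invariant pseudometric on $E$. Then there are a full set $X'$, a Polish group $H$ with a compatible conjugation-invariant norm $\|\cdot\|$, and a Borel cocycle $c:E\res X'\to H$ such that $\|c(x,y)\|\ge d(x,y)$ for all $(x,y)\in E\res X'$.
\end{theorem}

The vertical sections of an $\eta$-isometric set have $d$-diameter at most $\eta$, so every orbit is $d$-separable. Hence the Borel set $X'$ of points around which every $d$-ball is nonmeager in the orbit is full. Until the theorem is proved we work in $X'$ and write $E$ for $E\res X'$.

\subsection{Predicates and types}

Give the square of each class the pseudometric $d(x,x')+d(y,y')$. A \textbf{predicate} is a Borel function $\theta:E\to[0,1]$ which is $1$-Lipschitz on each such square. For example $d$ is a predicate, and so is the \emph{reversal} $(x,y)\mapsto\theta(y,x)$ of a predicate $\theta$.

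Let $\Theta$ be a finite set of predicates, let $m\ge1$, and let $q\in[0,1]^{m\times\Theta}$. Define
\[ \psi_q(x,y)=\inf\Big\{\max_{i<m,\ \theta\in\Theta}|\theta(z_i,z_{i+1})-q(i,\theta)|\ \Big|\ z_0,\ldots,z_m\in[x]_E,\ z_0=y,\ z_m=x\Big\}. \]
This is again a predicate. It is clearly $1$-Lipschitz. Since $d$-balls are nonmeager, $\psi_q(x,y)<r$ holds iff it is witnessed by $z_i=g_ix$ for a nonmeager set of $(g_1,\ldots,g_{m-1})$, so it is Borel.

For $k\ge1$ put $a_k=2^{-k-3}$, and fix a countable cover of $E$ by $a_k$-isometric Borel sets. A \textbf{type} is a triple $(k,j,P)$, where $j<2^k$ and $P$ belongs to the $k$th cover. We identify the types with the positive integers, and write $k_t$ for the first entry of the type $t$.

For $t=(k,j,P)$ and $p\in E$, let $\delta_t(p)\in[0,\infty]$ be the infimum of those $r$ such that $P$ meets the $r$-ball around $p$ in a nonmeager subset of the square of the orbit. Then
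\[ \theta_t=\min\big(1,\max(0,\delta_t-a_k)\big) \]
is a predicate. These predicates have two properties.
\begin{enumerate}
\item[(T1)] For all $p\in E$, $k\ge1$ and $j<2^k$ there is a type $t=(k,j,P)$ with $\theta_t(p)=0$.
\item[(T2)] If $x\mathrel{E}x'$ and $\theta_t(x,y),\theta_t(x',y')\le a_{k_t}$, then $|d(x,x')-d(y,y')|\le2^{-k_t}$.
\end{enumerate}
The first holds because the $a_k$-ball around $p$ is nonmeager. In the second, both pairs are within $3a_{k_t}$ of elements of $P$, so the difference is at most $7a_{k_t}$.

Choose $\eta_t>0$ such that
\[ 16t\eta_t\le2^{-k_t}\qquad\text{and}\qquad8\sum_{u>t}\eta_u\le\eta_t. \]
We define finite sets of predicates $\Theta_t$, starting with $\Theta_0=\{d\}$. Let $\Theta_t$ consist of the following predicates and their reversals: the members of $\Theta_{t-1}$, the predicate $\theta_t$, and all $\psi_q$ such that $q\in[0,1]^{m\times\Theta_{t-1}}$, $m\le4t$, and the entries of $q$ are integer multiples of $\eta_t$. The \textbf{$t$-error} of two pairs $p,p'\in E$ is the largest of the numbers
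\[ \theta_t(p),\qquad\theta_t(p'),\qquad|\theta(p)-\theta(p')|\quad(\theta\in\Theta_t). \]
Here $p$ and $p'$ may come from different classes.

\subsection{Planar diagrams}

\begin{definition}
A \textbf{diagram} is a finite connected graph drawn on the sphere, possibly with loops and multiple edges, together with one additional half-edge with a free end, called the \emph{root}, and the following data.
\begin{enumerate}
\item Every half-edge is labelled by an element of $E$. All labels at a given vertex come from the same class.
\item Every edge has a type $s$, and its two halves are ordered. If their labels are $(x,y)$ and $(y',x')$, in that order, the \emph{error} of the edge is the $s$-error of $(x,y)$ and $(x',y')$.
\end{enumerate}
Suppose that a half-edge labelled $(x,y)$ is followed counterclockwise at its vertex by one labelled $(z,w)$. (At a vertex with one half-edge, it follows itself.) We give the corner between them the weight $d(y,z)$. The \textbf{gap} of the diagram is the sum of the weights of all corners. Its \textbf{cost} is the sum of $2^{-k_s}$ over its edges, where $s$ is the type of the edge.
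\end{definition}

Call a diagram \emph{$t$-admissible} if its edges have distinct types, all at most $t$, and an edge of type $s$ has error at most $\eta_s+8\sum_{u>t}\eta_u$.

\begin{lemma}\label{lm:diagram}
If $p$ is the label of the root of a $t$-admissible diagram, then $d(p)$ is at most the gap plus the cost.
\end{lemma}

\begin{proof}
We use induction on $t$. For $t=0$ there are no edges, and the gap is $d(p)$. Let $t\ge1$. If no edge has type $t$, the diagram is $(t-1)$-admissible. Otherwise let $e$ be the edge of type $t$, with halves labelled $(x,y)$ and $(y',x')$. Its error is at most $2\eta_t\le a_{k_t}$.

\emph{Case 1: $e$ is not a loop.} Let $v$ be an endpoint of $e$ which does not carry the root, and let $v'$ be the other endpoint. We move the labels at $v$ into the class of $v'$ and then contract $e$. Since $\Theta_t$ is closed under reversal, the argument is the same whichever half of $e$ is at $v$. Say it is the half labelled $(x,y)$.

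Let the other labels at $v$, read counterclockwise from that half, be
\[ (z_1,z_2),\ (z_3,z_4),\ \ldots,\ (z_{2n-1},z_{2n}), \]
and put $m=2n+1$, $z_0=y$ and $z_m=x$. We have $0\le n\le2(t-1)$, so $m\le4t$. Hence there is $\psi_q\in\Theta_t$ such that $|\theta(z_i,z_{i+1})-q(i,\theta)|<\eta_t$ for all $i<m$ and $\theta\in\Theta_{t-1}$. Then $\psi_q(x,y)<\eta_t$, so $\psi_q(x',y')<3\eta_t$. This gives points $y'=z'_0,z'_1,\ldots,z'_m=x'$ in the class of $x'$ with
\begin{equation}\label{eq:transport}
|\theta(z_i,z_{i+1})-\theta(z'_i,z'_{i+1})|<4\eta_t\qquad(i<m,\ \theta\in\Theta_{t-1}).
\end{equation}
Replace each label $(z_{2i-1},z_{2i})$ by $(z'_{2i-1},z'_{2i})$ and contract $e$. In the cyclic order at $v'$, these $n$ labels take the place of $(y',x')$. By \eqref{eq:transport} every error grows by at most $8\eta_t$, so the new diagram is $(t-1)$-admissible. Its root has the same label.

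The corners at $v$ contributed $\sum_{i\le n}d(z_{2i},z_{2i+1})$ to the old gap. By the triangle inequality at $y'$ and $x'$, the new gap is at most the old gap with this sum replaced by $\sum_{i\le n}d(z'_{2i},z'_{2i+1})$. Since $d\in\Theta_{t-1}$, the gap grows by at most $4(n+1)\eta_t\le8t\eta_t\le2^{-k_t}$. The cost drops by $2^{-k_t}$, so the induction hypothesis finishes this case.

\emph{Case 2: $e$ is a loop at a vertex $v$.} The cyclic order at $v$ has the form
\[ (x,y),\ L_1,\ (y',x'),\ L_2, \]
where $L_1$ and $L_2$ are lists of half-edges. The loop divides the sphere into two discs, one containing $L_1$ and the other $L_2$. Delete $e$ and split $v$ in two. This gives two connected graphs, one in each disc. Let $\gamma_1$ and $\gamma_2$ be the total weights of the original corners in the two discs, and let $\beta_1$ and $\beta_2$ be the costs of the two graphs. Suppose that the root is on the side of $L_2$; the other case is symmetric.

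Give the first graph a root labelled $(y',y)$, placed where $e$ was. The result is a $(t-1)$-admissible diagram with gap $\gamma_1$, so $d(y,y')\le\gamma_1+\beta_1$. By (T2),
\[ d(x,x')\le\gamma_1+\beta_1+2^{-k_t}. \]
The second graph is a $(t-1)$-admissible diagram with the original root. By the triangle inequality its gap is at most $\gamma_2+d(x,x')$. Hence $d(p)\le\gamma_1+\gamma_2+\beta_1+\beta_2+2^{-k_t}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cocycle}]
For $k\ge1$ define a countable Borel partition $\mcQ_k$ of $E$ as follows. Two pairs $p,p'$ are in the same piece if for each $j<2^k$, the least type $t$ given by (T1) is the same for $p$ and $p'$, and $\lfloor\theta(p)/\eta_t\rfloor=\lfloor\theta(p')/\eta_t\rfloor$ for all $\theta\in\Theta_t$. Then the $t$-error of $p$ and $p'$ is at most $\eta_t$ for each of these $2^k$ types.

In the free group on the set $X'$, put $c(x,y)=xy^{-1}$ for $(x,y)\in E$. This is a cocycle. A \emph{$k$-relator} is a word $c(p)c(p')^{-1}$ with $p,p'$ in the same piece of $\mcQ_k$. Let $\|w\|$ be the infimum of $1$ and all sums $\sum_i2^{-k(i)}$ such that
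\[ w=\prod_iu_ir_iu_i^{-1},\qquad r_i\text{ a $k(i)$-relator}, \]
where the $u_i$ are arbitrary words. This function is symmetric, subadditive and conjugation-invariant.

\begin{claim}
$\|c(x,y)\|\ge d(x,y)$ for all $(x,y)\in E$.
\end{claim}

\begin{proof}
Take an expression for $xy^{-1}$ as above with $\sum_i2^{-k(i)}<1$. For each $k$, fewer than $2^k$ indices have $k(i)=k$. So we can give the relators distinct types $t(i)$, with $k_{t(i)}=k(i)$, such that the two pairs in $r_i$ have $t(i)$-error at most $\eta_{t(i)}$.

We build a diagram as in van Kampen's lemma. Write the unreduced word $yx^{-1}\prod_iu_ir_iu_i^{-1}$ along a horizontal line. It reduces to the empty word, so its letters can be joined in inverse pairs by disjoint arcs above the line. Each relator has the form $(x_iy_i^{-1})(y_i'x_i'^{-1})$. Call these two factors, and also the initial $yx^{-1}$, \emph{syllables}, and label a syllable $zw^{-1}$ by $(z,w)$. Below the line draw, without crossings:
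\begin{itemize}
\item an arc joining the two letters of each syllable;
\item for each $i$, a \emph{bridge} joining the two syllable arcs of $r_i$ from below;
\item nested arcs joining each letter of $u_i$ to the corresponding letter of $u_i^{-1}$;
\item a root hanging below the arc of the initial syllable.
\end{itemize}

The arcs, not counting the bridges and the root, form disjoint simple closed curves. Every arc joins a positive letter to a negative one, so we can orient the curves to cross the line downward at positive letters and upward at negative letters. Each syllable arc is then traversed from left to right. Hence all bridges, and the root, are attached on the right-hand side of the oriented curves. Arcs other than syllable arcs join occurrences of the same generator. So the labels along a curve read $(z_0,z_1),(z_1,z_2),\ldots,(z_n,z_0)$, and in particular they come from one class.

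Keep only the connected component of the root in the union of the curves and bridges. By connectedness, the open disc on the sphere to the left of each remaining curve misses this component. Collapse each of these discs, with its boundary, to a vertex. The bridges become edges, and we obtain a diagram with gap $0$, cost at most $\sum_i2^{-k(i)}$, and root labelled $(y,x)$. It is $t$-admissible for large $t$, so Lemma \ref{lm:diagram} gives $d(x,y)\le\sum_i2^{-k(i)}$.
\end{proof}

The image under $c$ of a piece of $\mcQ_k$ has diameter at most $2^{-k}$. Thus $c[E]$, and hence the subgroup which it generates, is separable. Let $H$ be the completion of the quotient of this subgroup by the elements of norm $0$. It is a Polish group with a compatible conjugation-invariant norm. The induced cocycle $c:E\to H$ is a uniform limit of Borel maps with countable range, so it is Borel.
\end{proof}

\subsection{The reduction}

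\begin{proposition}\label{pr:reduction}
If $E=E^G_X$ is Borel and $X$ is $\sigma$-steady, then $E$ is Borel reducible to the orbit equivalence relation of a free continuous action of a TSI Polish group.
\end{proposition}

\begin{proof}
Fix $\eps_i$-steady sets $A_i$, for $i\in\omega$, such that every point of some full set belongs to sets $A_i$ with $\eps_i$ arbitrarily small. After removing a thin set from $A_i$, we may assume that it is nonmeager in every orbit that it meets. Apply Lemma \ref{lm:scale}, Proposition \ref{pr:metric} and Theorem \ref{th:cocycle} to each $A_i$. On a smaller full set $X'$ we get Borel cocycles $c_i$ into TSI Polish groups $H_i$ such that
\begin{equation}\label{eq:proper}
x,y\in A_i\ \text{ and }\ \|c_i(x,y)\|<1\quad\Longrightarrow\quad\rho(x,y)<3\eps_i.
\end{equation}
Let $H=\prod_iH_i$ and $c=(c_i)_i$. Since $X'$ is full, it is enough to reduce $E\res X'$.

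Let $H$ act on $Z=H\times X\times2^\omega$ by left translation in the first coordinate. This induces a Borel action on the Effros Borel space $\mathcal{F}(Z)$ of closed subsets of $Z$. For $x\in X'$ define $\varphi_x:[x]_E\cap X'\to Z$ by
\[ \varphi_x(y)=\big(c(x,y),\ y,\ \{i\mid y\in A_i\}\big). \]
If $\varphi_x(y_n)\to\varphi_x(y)$, then $c(y,y_n)\to1$, and $y_n$ eventually lies in any given $A_i$ which contains $y$. So $\rho(y_n,y)\to0$ by \eqref{eq:proper}. On the other hand $\varphi_x$ is Borel, so it is $\rho$-continuous on a dense $G_\delta$ subset $R_x\subseteq X'$ of the orbit. Thus $\varphi_x[R_x]$ is homeomorphic to the Polish space $R_x$. It is therefore a dense $G_\delta$ subset of its closure, which we call $\Phi(x)$.

The set $\Phi(x)$ meets an open set $O$ iff $\varphi_x(gx)$ is defined and lies in $O$ for nonmeagerly many $g$. So $\Phi:X'\to\mathcal{F}(Z)$ is Borel and does not depend on the choice of $R_x$. If $x\mathrel{E}x'$, then $\Phi(x)=c(x,x')\Phi(x')$. Conversely, suppose that $\Phi(x)=h\Phi(x')$. By the Baire category theorem $\varphi_x[R_x]$ meets $h\varphi_{x'}[R_{x'}]$. So some $y$ lies in both orbits and satisfies $c(x,y)=hc(x',y)$. Hence $x\mathrel{E}x'$ and $h=c(x,x')$.

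This shows that $\Phi$ is a reduction and that every $\Phi(x)$ has trivial stabilizer. The invariant analytic set $H\cdot\Phi[X']$ is disjoint from the invariant analytic set of points with nontrivial stabilizer. Separate them by an invariant Borel set \cite[14.14]{Kec95}, and make that set a Polish $H$-space by Proposition \ref{pr:topology}.
\end{proof}

\section{Towers over trees}\label{sec:towers}

We now build the space for Theorem \ref{th:nodichotomy}. It is fibered over the trees $T_\alpha$ of (E4). A branch of $T_\alpha$ lets us classify most of the fiber over $\alpha$, while a classification by a non-Archimedean TSI group would let us define a branch.

Let $\Lambda$ be the discrete group of finite subsets of $\omega$ under symmetric difference, written additively, and let $I=\omega^{<\omega}\times\omega$. Define Polish spaces $L_0=\Lambda$ and $L_{m+1}=L_m^I$.

\begin{definition}
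Let $T$ be a tree on $\omega$. A \textbf{$T$-tower} is a sequence of countably infinite sets $S_m\subseteq L_m$, with $S_0=\Lambda$, such that for all $m$ and all $a,a'\in S_{m+1}$:
\begin{enumerate}
\item $\{a(s,n)\mid n\in\omega\}=S_m$ for every $s\in\omega^{<\omega}$;
\item there is a finite bound on the lengths of chains in $\{s\in T\mid a(s,\cdot)\ne a'(s,\cdot)\}$.
\end{enumerate}
\end{definition}

For this section, let $X$ be the set of sequences $x=(\alpha,x_1,x_2,\ldots)$ such that $\alpha\in2^\omega$ and the $x_m$ are injective enumerations of the levels $S_m(x)$ of a $T_\alpha$-tower. This is a Borel set, and $S_\infty^\omega$ acts on it by permuting the enumerations. We make it a Polish $S_\infty^\omega$-space by Proposition \ref{pr:topology}. Its orbit equivalence relation $E$ holds between two points iff they have the same $\alpha$ and the same tower, so $E\le_B{=^+}$.

\subsection{Classification along a branch}

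Let $b:2^\omega\to\omega^\omega$ be Borel and let $h\in\omega^\omega$. Let $X_{b,h}$ be the invariant Borel set of those $x=(\alpha,x_1,\ldots)$ such that $b(\alpha)$ is a branch of $T_\alpha$, and for all $m$, $a\in S_{m+1}(x)$ and $a'\in S_m(x)$ there are infinitely many $k$ with
\[ a'\in\{a(b(\alpha)\res k,n)\mid n\le h(k)\}. \]

\begin{lemma}\label{lm:branch}
$E\res X_{b,h}\le_BE_0^\omega$.
\end{lemma}

\begin{proof}
Let $J=\{(k,n)\mid n\le h(k)\}$. Define $f_m(x)\in L_m^J$ by $f_m(x)(k,n)=a(b(\alpha)\res k,n)$, where $a=x_{m+1}(0)$. Its range is $S_m(x)$, and it takes each of its values infinitely often. By condition (2), using another $a\in S_{m+1}(x)$ changes only finitely many entries. So $x\mathrel{E}x'$ iff $x$ and $x'$ have the same $\alpha$ and, for every $m$, $f_m(x)$ and $f_m(x')$ differ in finitely many entries.

On the Borel set of those elements of $L_m^J$ which take each of their values infinitely often, finite changes preserve the range. So there the relation of differing in finitely many entries has countable classes. It is also an increasing union of smooth relations, so it is Borel reducible to $E_0$ by \cite{DJK94}.
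\end{proof}

\subsection{Generic towers}

Fix $\alpha$ and write $T=T_\alpha$. Let $\mcN$ be the closed set of those $\xi\in\Lambda^I$ for which $\{s\in T\mid\xi(s,\cdot)\ne0\}$ is an antichain. Let $\mcA=\Lambda^I\times\mcN^\omega$. We identify $(v,\xi_0,\xi_1,\ldots)\in\mcA$ with the affine map
\[ u:\Lambda\to\Lambda^I,\qquad u(\lambda)=v+\sum_{k\in\lambda}\xi_k. \]
For $m\le\omega$ we write elements of $\mcA^m$ as $u=(u_1,u_2,\ldots)$. Basic open sets in these spaces are the nonempty sets which prescribe finitely many $\Lambda$-valued coordinates. The spaces are recursively presented relative to $\alpha$.

The group $\Gamma=\Lambda\rtimes S_\infty$ acts on $\Lambda$ by affine bijections, and $\Gamma^m$ acts continuously on $\mcA^m$ by
\[ (\gamma u)_j(\lambda)=\gamma_{j-1}\circ u_j(\gamma_j^{-1}\lambda),\qquad\text{where }\gamma_0=\mathrm{id}. \]
Every basic open set is preserved by an open subgroup.

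Given $u\in\mcA^\omega$, define $a^j_\lambda\in L_j$ by
\[ a^0_\lambda=\lambda,\qquad a^j_\lambda(i)=a^{j-1}_{u_j(\lambda)(i)}\quad(i\in I). \]
For generic $u$, every $u_j$ is injective and every $u_j(\lambda)(s,\cdot)$ is onto $\Lambda$. Then the sets $\{a^j_\lambda\mid\lambda\in\Lambda\}$ form a $T$-tower, and a recursive enumeration of $\Lambda$ gives a point $x(u)\in X$. Replacing $u$ by $\gamma u$ replaces $a^j_\lambda$ by $a^j_{\gamma_j^{-1}\lambda}$, so $x(\gamma u)\mathrel{E}x(u)$.

\begin{lemma}\label{lm:transitive}
Let $l<m\le\omega$. For generic $u\in\mcA^m$, the orbit of $u$ under the subgroup $\{\gamma\mid\gamma_1=\cdots=\gamma_l=1\}$ is dense among the sequences with the same first $l$ terms as $u$.
\end{lemma}

\begin{proof}
The action of $\Gamma$ on $\mcA$ by precomposition is topologically transitive. Indeed, given two basic open sets, first permute the $\xi_k$ so that the two sets constrain disjoint sets of indices $k$. Then use a translation to add to $v$ a sum of unconstrained $\xi_k$. Since $\mcN$ contains every function supported on one coordinate, this can change finitely many values of $v$ in any desired way.

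So for generic $u$, every $u_j$ has a dense orbit under precomposition. This property is preserved by composition on the left with an element of $\Gamma$. We can therefore choose $\gamma_{l+1},\gamma_{l+2},\ldots$ one after another to move $u$ into a given basic open set.
\end{proof}

We will use the topological zero-one law \cite[8.46]{Kec95} in the following form. Suppose that a group acts on a Polish space $P$ by homeomorphisms with a dense orbit, and that each group element preserves a given Borel function on $Q\times P$ generically. Then the function generically depends only on the coordinate in $Q$. In our spaces, if the function is $\Delta^1_1(\alpha)$, then by (E1) its generic value is a $\Delta^1_1(\alpha)$ function of that coordinate.

\begin{proposition}\label{pr:ergodic}
Let $F$ be a countable Borel equivalence relation on $\omega^\omega$, and let $m\le\omega$. Suppose that $\varphi:\mcA^m\to\omega^\omega$ is $\Delta^1_1(\alpha)$, and that for every $\gamma\in\Gamma^m$ we have $\varphi(\gamma u)\mathrel{F}\varphi(u)$ for generic $u$. Then $\varphi$ maps a comeager set into one $F$-class.
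\end{proposition}

\begin{proof}
Write $F$ as the union of the graphs of countably many Borel maps $\tau_n$. We use induction on $m$, the case $m=0$ being trivial.

\emph{Step 1: it is enough to find $l<m$ and a basic open set on which $\varphi$ generically depends only on $u\res l=(u_1,\ldots,u_l)$.}
Suppose that $\varphi(u)=\varphi_0(u\res l)$ for generic $u\in O_1\times O_2$, where $O_1\subseteq\mcA^l$ and $\varphi_0$ is $\Delta^1_1(\alpha)$. Fix a recursively enumerated dense subgroup of $\Gamma^l$. For generic $q\in\mcA^l$, let $\gamma_q$ be its first element which moves $q$ into $O_1$, and put $\psi(q)=\varphi_0(\gamma_qq)$. By Lemma \ref{lm:transitive}, for generic $u$ we can then move the remaining terms into $O_2$, using an element of a fixed countable dense subgroup. Hence $\varphi(u)\mathrel{F}\psi(u\res l)$ for generic $u$. Since $u\mapsto u\res l$ is equivariant, the induction hypothesis applies to $\psi$.

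\emph{Step 2: local invariance.}
There are $n$ and nonempty open sets $M\subseteq\Gamma^m$ and $O'\subseteq\mcA^m$ such that $\varphi(\gamma u)=\tau_n(\varphi(u))$ for generic $(\gamma,u)\in M\times O'$. We may take $M$ to be a left coset of an open subgroup which preserves $O'$. Every element of the open subgroup $MM^{-1}$ can be written as $\gamma'\gamma^{-1}$ with $\gamma,\gamma'$ in any given comeager subset of $M$. So every such element preserves $\varphi$ generically on $MO'$. After shrinking, we have a basic open set $O$ and an open subgroup $\Gamma'$ which preserves $O$, such that each element of $\Gamma'$ preserves $\varphi$ generically on $O$.

If $m=\omega$, choose $l$ such that $O$ constrains only $u\res l$ and $\Gamma'$ contains the subgroup of Lemma \ref{lm:transitive}. The zero-one law and Step 1 finish this case. From now on $m\ge1$ is finite, and we write $u=(q,v,\xi_0,\xi_1,\ldots)$ with $q\in\mcA^{m-1}$.

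\emph{Step 3: removing the $\xi_k$.}
Choose $l$ such that $O$ does not constrain the $\xi_k$ with $k\ge l$, and $\Gamma'$ contains all permutations of them. By the zero-one law, $\varphi(u)=\varphi_0(q,v,\bar\xi)$ generically on $O$, where $\bar\xi=(\xi_k)_{k<l}$. Exchanging $\bar\xi$ with $\bar\xi'=(\xi_{l+k})_{k<l}$ shows that $\varphi_0(q,v,\bar\xi)\mathrel{F}\varphi_0(q,v,\bar\xi')$ generically on a nonempty open set. So on a smaller basic open set we generically have $\varphi_0(q,v,\bar\xi)=\tau_n(\varphi_0(q,v,\bar\xi'))$ for a fixed $n$. The right side does not involve $\bar\xi$. Hence there are basic open sets $O_0\subseteq\mcA^{m-1}\times\Lambda^I$ and $O_0'\subseteq\mcN^\omega$ and a $\Delta^1_1(\alpha)$ function $\chi$ such that $\varphi(u)=\chi(q,v)$ generically on $O_0\times O_0'$.

By permuting the $\xi_k$, we get $\varphi(u)\mathrel{F}\chi(q,v)$ generically on $O_0\times\mcN^\omega$. Translation by $\{0\}\in\Lambda$ replaces $v$ by $v+\xi_0$. Therefore
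\begin{equation}\label{eq:noise}
\chi(q,v+\xi)\mathrel{F}\chi(q,v)\quad\text{for generic }(q,v,\xi)\in O_0\times\mcN\text{ with }(q,v+\xi)\in O_0.
\end{equation}

\emph{Step 4: removing $v$.}
Let $\lambda\delta_i\in\Lambda^I$ be the function with value $\lambda$ at $i$ and $0$ elsewhere. Say that $\chi$ \emph{ignores} $i\in I$ on a basic open set $O'\subseteq O_0$ if for every $\lambda\in\Lambda$ we have $\chi(q,v+\lambda\delta_i)=\chi(q,v)$ for generic $(q,v)$ such that both points lie in $O'$. This property passes to basic open subsets of $O'$.

\begin{claim}\label{cl:ignore}
Let $O'\subseteq O_0$ be basic open and let $s\in T$. There are a basic open $O''\subseteq O'$ and a finite antichain $B\subseteq T$ containing $s$ such that, on $O''$, $\chi$ ignores every $(s',n)$ for which $s'\notin T$ or $B\cup\{s'\}$ is an antichain.
\end{claim}

\begin{proof}
Let $\Xi\subseteq\mcN$ be a basic open set which requires $\xi$ to vanish at the coordinates of $v$ prescribed by $O'$, and to be nonzero at some other coordinate of the form $(s,n)$. Adding $\xi\in\Xi$ to $v$ preserves $O'$. By \eqref{eq:noise} there are basic open sets $O_1\subseteq O'$ and $\Xi_1\subseteq\Xi$ and one of the maps $\tau_k$ such that
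\[ \chi(q,v+\xi)=\tau_k(\chi(q,v))\quad\text{generically on }O_1\times\Xi_1. \]
We may assume that $O_1$ and $\Xi_1$ prescribe $v$ and $\xi$ on the same finite set $I_0\subseteq I$. Then $O''=\{(q,v+\xi)\mid(q,v)\in O_1\}$ is the same basic open subset of $O'$ for all $\xi\in\Xi_1$. Let $B$ be the set of nodes of $T$ at which $\Xi_1$ prescribes a nonzero value.

Let $i=(s',n)$ be as in the claim and let $\lambda\in\Lambda$. If $i\in I_0$ there is nothing to prove. Otherwise choose $\mu\in\Lambda\setminus\{0,\lambda\}$. By the assumption on $s'$, the open set $\Xi_2=\{\xi\in\Xi_1\mid\xi(i)=\mu\}$ is nonempty. The map $\xi\mapsto\xi+\lambda\delta_i$ does not change supports on $\Xi_2$, so it is a homeomorphism of $\Xi_2$ onto an open subset of $\Xi_1$. Thus $\chi(q,v+\xi+\lambda\delta_i)=\chi(q,v+\xi)$ generically on $O_1\times\Xi_2$. Now fix a generic $\xi\in\Xi_2$.
\end{proof}

Let $I_s=\{(s',n)\in I\mid s'\supseteq s\}$. Call $s\in T$ \emph{active} if there is a basic open $O'\subseteq O_0$ which has no basic open subset on which $\chi$ ignores all of $I_s$. By (E1) the set of active nodes is $\Delta^1_1(\alpha)$.

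We show that every active node $s$ has an active child. Let $O'$ witness that $s$ is active. By Claim \ref{cl:ignore} we may shrink $O'$ so that $\chi$ ignores all $(s',n)$ with $s'=s$ or $s'\notin T$. So $s$ must have a child in $T$. Apply the claim to that child, and let $O''$ and $B$ be the result. No element of $B$ is an initial segment of $s$. Let $s_1,\ldots,s_r$ be the children of $s$ which have an extension in $B$. Then on $O''$, $\chi$ ignores all of $I_s\setminus(I_{s_1}\cup\cdots\cup I_{s_r})$. If no $s_j$ were active, we could shrink $O''$ another $r$ times so that $\chi$ ignores all of $I_s$, contrary to the choice of $O'$.

If the empty sequence were active, then always passing to the least active child would give a $\Delta^1_1(\alpha)$ branch of $T$, contradicting (E4). So $\chi$ ignores all of $I$ on some basic open set. By the zero-one law it generically depends only on $q$ there, and Step 1 applies.
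\end{proof}

\section{Applications}

We can now prove the results stated in the introduction.

\subsection{An obstruction to classifiability}

\obstructionthm

\begin{proof}
Let $V$ and $U_0$ be as in Definition \ref{def:shear}. Suppose that $f:C\to Z$ is a Baire-measurable reduction to $E^H_Z$, where $H$ is TSI. We may assume that $C$ is $G_\delta$ and $f$ is continuous. By the Jankov--von Neumann theorem \cite[18.1]{Kec95}, there is a $\sigma(\BSigma^1_1)$-measurable map $k:H\cdot f[C]\to C$ with $f(k(z))\in Hz$. Since $f$ is a reduction, $k(hf(x))\in Gx$ for all $h\in H$ and $x\in C$.

Choose a symmetric open neighborhood $V'$ of the identity with $V'V'\subseteq V$. For $a\in D$ and nonempty basic open $N\subseteq H$, let
\[ A_{a,N}=\{x\in C\mid\forall^*h\in N\ \ x\in V'a\,k(hf(x))\}. \]
The relation under the quantifier is obtained from $\sigma(\BSigma^1_1)$ sets by the Souslin operation. So this relation and its sections have the Baire property, and therefore so does $A_{a,N}$. Since $V'D=G$, the Baire category theorem in $H$ shows that these sets cover $C$. Fix $A=A_{a,N}$ which is comeager in a nonempty open $U_1\subseteq U_0$. Then
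\begin{equation}\label{eq:back}
x,x'\in A\ \text{ and }\ f(x')\in N^{-1}Nf(x)\quad\Longrightarrow\quad x'\in Vx.
\end{equation}
Indeed, if $f(x')=uf(x)$ with $u\in N^{-1}N$, then for generic $h\in N\cap Nu^{-1}$ both $x$ and $x'$ lie in $V'a\,k(hf(x'))$.

Let $Q\subseteq H$ be a symmetric conjugation-invariant open neighborhood of the identity with $Q^4\subseteq N^{-1}N$. Repeat the argument with the sets
\[ \{x\in C\mid\forall^*g\in M\ \ gx\in C\text{ and }f(x)\in Qbf(gx)\}, \]
where $b$ ranges over a countable dense subset of $H$ and $M$ over nonempty basic open subsets of $G$. They cover the comeager set $C\cap C^{*G}$. One of them, $A'$, is comeager in a nonempty open $U\subseteq U_1$, and with $W=M^{-1}M$ we have
\begin{equation}\label{eq:forth}
x,x'\in A'\ \text{ and }\ x'\in Wx\quad\Longrightarrow\quad f(x')\in Q^2f(x).
\end{equation}

Let $g$ shear $O\subseteq U\cap g^{-1}U$ from $W$ out of $V$. For some $b\in H$, the analytic set $B=\{x\in C\cap g^{-1}C\mid f(gx)\in Qbf(x)\}$ is comeager in a nonempty open $O'\subseteq O$. Take $w$ and $O''$ as in Definition \ref{def:shear}. For generic $x\in O''$ we have $x,wx\in A'\cap B$ and $gx,gwx\in A$. By \eqref{eq:forth},
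\[ f(gwx)\in Qbf(wx)\subseteq QbQ^2f(x)\subseteq QbQ^2b^{-1}Qf(gx)=Q^4f(gx). \]
So $gwx\in Vgx$ by \eqref{eq:back}, a contradiction.
\end{proof}

The example in the next proof is the $\mathbb{Z}$-jump of $E_0$ from \cite{CC22}, with an extra coordinate that records the shift.

\unbalancedcor

\begin{proof}
Let $X_0$ be the set of aperiodic points of $2^{\mathbb{Z}}$, and let $X=X_0\times(2^\omega)^{\mathbb{Z}}$. The group $\Lambda$ acts on $2^\omega$ by translation and induces $E_0$. Let $G=\Lambda^{\mathbb{Z}}\rtimes\mathbb{Z}$ act on $X$, with $\Lambda^{\mathbb{Z}}$ acting on the second factor and $\mathbb{Z}$ shifting both factors. The action is free, so $E=E^G_X$ is Borel.

We check that $X$ is sheared, with $U_0=X$ and $V=\{\lambda\in\Lambda^{\mathbb{Z}}\mid\lambda_0=0\}$. Given $U$ and $W$, let $g$ be the shift which moves coordinate $n$ to coordinate $0$. For large $n$, the set $O=U\cap g^{-1}U$ is nonempty and $W$ contains all elements of $\Lambda^{\mathbb{Z}}$ supported at $n$. Every basic open subset of $O$ is preserved by some nontrivial such element $w$, and $gwg^{-1}\notin V$. So Theorem \ref{th:obstruction} applies.

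Now let $f$ be a Baire-measurable homomorphism to $E$ from a generically $E_0$-ergodic relation. The shift relation on $X_0$ is Borel reducible to $E_0$. So on an invariant comeager set, the first coordinate of $f$ lies in the shift orbit of a single point $z$. On that set, shift each value of $f$ by the unique amount which makes its first coordinate $z$. Each remaining coordinate, extended by a constant to the whole domain, is then a homomorphism to $E_0$, and so it sends a comeager set into one class. Thus $f$ sends a comeager set into one $E$-class.

The last statement follows because generically unbalanced actions have meager orbits and are generically $E_0$-ergodic \cite{AP21}.
\end{proof}

\subsection{The dichotomy}

\dichotomythm

\begin{proof}
A continuous $G$-embedding is a Borel reduction, so the alternatives are exclusive by Theorem \ref{th:obstruction}. By Proposition \ref{pr:reduction}, it is enough to show that $X$ is $\sigma$-steady or (2) holds.

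We work relative to a real for which $G$ and $X$ are recursively presented, and for which the group operations, the norm, the action, $\rho$, and an enumeration of $D$ are $\Delta^1_1$. Let $X_0$ be the complement of the union of all thin $\Delta^1_1$ sets. It is full and $D$-invariant. By (E1) and (E2), it is $\Sigma^1_1$ and has no nonempty thin $\Sigma^1_1$ subset. For every $\Delta^1_1$ set $A$ we have $A\cap X_0=A^\circ\cap X_0$.

Fix a rational $\eps>0$. For $g\in D$ and rational $\delta>0$, call a set $B$ \emph{$(g,\delta)$-flat} if
\[ x,x'\in B\ \text{ and }\ \rho(x,x')<\delta\quad\Longrightarrow\quad\rho(gx,gx')\le\eps. \]
Let $K_{g,\delta}$ be the complement of the union of all $(g,\delta)$-flat $\Delta^1_1$ sets. By (E2) it is $\Sigma^1_1$, uniformly in $g$ and $\delta$, and it has no nonempty $(g,\delta)$-flat $\Sigma^1_1$ subset. Call a set $A$ \emph{$\delta$-good} if
\[ A\cap g^{-1}A\cap K_{g,\delta}=\emptyset\quad\text{for all }g\in D. \]
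Let $K$ be the set of points of $X_0$ which lie in no $\delta$-good $\Delta^1_1$ set for any $\delta$. Again by (E2), $K$ is $\Sigma^1_1$ and no nonempty $\Sigma^1_1$ subset of $K$ is $\delta$-good for any $\delta$.

\begin{claim}
If $A$ is $\Delta^1_1$ and $\delta$-good, then $A\cap X_0$ is $3\eps$-steady.
\end{claim}

\begin{proof}
Let $x,y\in A\cap X_0$ lie in one orbit. Since $y\in A^\circ$, there is $g\in D$ with $gx\in A^\circ$ and $\rho(gx,y)<\eps$. As $gx\in X_0$, we have $gx\in A$. So $x\notin K_{g,\delta}$, and $x$ lies in a $(g,\delta)$-flat $\Delta^1_1$ set $B$. The countably many sets $\{(x,y)\mid x\in B,\ \rho(gx,y)<\eps\}$ obtained in this way, restricted to $A\cap X_0$, witness the claim.
\end{proof}

So if $K$ is empty for every rational $\eps>0$, then $X$ is $\sigma$-steady. Fix $\eps$ for which $K\ne\emptyset$. We construct a sheared space.

Give the $D$-invariant set $\Omega=X_0\cap X_{\mathrm{low}}$ the Gandy--Harrington topology, which is Polish. Let $\mcS$ be the family of its nonempty $\Sigma^1_1$ subsets. No $S\in\mcS$ is thin, so $S\cap S^\circ\in\mcS$ for every $S\in\mcS$. Let $\mcM$ be the $\sigma$-ideal of Borel subsets of $X$ whose preimage under the action map $G\times\Omega\to X$ is meager. It is $G$-invariant and contains all thin Borel sets. Call a Borel set \emph{positive} if it is not in $\mcM$.

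\begin{claim}\label{cl:positive}
Every $S\in\mcS$ is positive, and every positive Borel set contains some $S\in\mcS$ modulo $\mcM$.
\end{claim}

\begin{proof}
Let $N\subseteq G$ be nonempty and open, and let $S,S_1\in\mcS$ with $S_1\subseteq NS$. Pick $g\in N$ and $x\in S$ with $gx\in S_1^\circ$. Then $x\in S_1^{*N'}$ for some nonempty basic open $N'\subseteq N$. So $S'=S\cap S_1^{*N'}$ belongs to $\mcS$, and the preimage of $S_1$ is comeager in $N'\times S'\subseteq N\times S$. Taking $N=G$ and $S=S_1$ proves the first statement.

For any $N$ and $S$ we have $NS\cap\Omega\in\mcS$, since $N$ meets $D$. Hence the preimage of a dense open subset of $\Omega$ is nonmeager in every set $N\times S$, and so it is comeager. Thus $X\setminus\Omega$ and all meager Borel subsets of $\Omega$ belong to $\mcM$. A positive Borel set is therefore comeager in some $S\in\mcS$, and it contains $S$ modulo $\mcM$.
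\end{proof}

For $g,w\in D$ let $B_{g,w}=\{x\mid\rho(gx,gwx)>\eps\}$. The function $x\mapsto\rho(gx,gwx)$ is $\rho$-continuous. So $B_{g,w}$ is $\rho$-open, and $gwx\notin V_\eps gx$ for all $x\in B_{g,w}^\circ$. By Proposition \ref{pr:topology}, refine the topology of $X$ so that $K^\circ$ and all the sets $B_{g,w}^\circ$ are open. Let $Y$ be the complement of the union of the open sets which belong to $\mcM$. It is closed and invariant, so it is a Polish $G$-space, and its inclusion into the original space is a continuous $G$-embedding. We have $X\setminus Y\in\mcM$, and every nonempty open subset of $Y$ is positive.

We show that $Y$ is sheared, with $V=V_\eps$ and $U_0=K^\circ\cap Y$. The set $U_0$ is nonempty because it contains $K\cap\Omega\in\mcS$ modulo $\mcM$. Let $U\subseteq U_0$ be nonempty and open, and let $W\supseteq V_\delta$ with $\delta$ rational. By Claim \ref{cl:positive}, some $S\in\mcS$ is contained in $U$ modulo $\mcM$, and after intersecting with $K$ we may assume that $S\subseteq K$. Since $S$ is not $\delta$-good, there is $g\in D$ with
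\[ S_1=S\cap g^{-1}S\cap K_{g,\delta}\in\mcS. \]
There are only countably many sets in $\mcS$, so we may assume that the topology above was also chosen to make $S'^\circ$ open for all $S'\in\mcS$. Then $O=S_1^\circ\cap U\cap g^{-1}U$ is open in $Y$. It is equal to $S_1$ modulo $\mcM$, so it is nonempty.

Let $O'\subseteq O$ be nonempty and open. As before, find $S_2\in\mcS$ with $S_2\subseteq S_1$ which is contained in $O'$ modulo $\mcM$. The set $S_2\cap S_2^\circ$ is not $(g,\delta)$-flat, so it contains points $x,x'$ with $\rho(x,x')<\delta$ and $\rho(gx,gx')>\eps$. Choose $w\in D\cap V_\delta$ with $wx$ so close to $x'$ that
\[ x\in S_2^\circ\cap w^{-1}S_2^\circ\cap B_{g,w}. \]
This set is $\rho$-open and nonempty, and it differs by a thin set from $S_3=S_2\cap w^{-1}S_2\cap B_{g,w}$. Hence $S_3\in\mcS$. The open set $O''=O'\cap w^{-1}O'\cap B_{g,w}^\circ$ contains $S_3$ modulo $\mcM$, so it is nonempty, and $gwy\notin Vgy$ for all $y\in O''$. Thus $g$ shears $O$ from $W$ out of $V$.
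\end{proof}

\shanicor

\begin{proof}
Let $X$ be the set of points in the domain of $E_\Pi$ in which every entry is repeated infinitely often in its row. Then $E_\Pi\le_BE_\Pi\res X$, and $E_\Pi\res X$ is induced by the group $G=S_\infty^\omega$ permuting each row. Make $X$ a Polish $G$-space. Let $Y$ be a Polish $G$-space with a continuous $G$-embedding into $X$, and identify $Y$ with its image. We show that $Y$ is not sheared.

Given $V$, choose $l$ such that $V$ contains every group element which fixes the positions $(n,i)$ with $n,i<l$. Let $W$ be the stabilizer of the positions $(n,0)$ with $n\le l$. Given $g\in G$ and a nonempty open $O\subseteq Y$, there is a nonempty open $O'\subseteq O$ such that for generic $x\in O'$, each $(gx)(n,i)$ with $n,i<l$ is computed from $x(n+1,0)$ by a program which does not depend on $x$. So for $w\in W$ and generic $x\in O'\cap w^{-1}O'$, the points $gx$ and $gwx$ agree at these positions. They lie in one orbit, so $gwx\in Vgx$. Hence $g$ does not shear $O$ from $W$ out of $V$, and Theorem \ref{th:dichotomy} applies.
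\end{proof}

\subsection{Non-Archimedean TSI groups}

\nodichotomythm

\begin{proof}
Let $X$ be the space of Section \ref{sec:towers}.

For (1), suppose that $f$ is a Borel reduction of $E$ to $E^H_Z$, where $H$ is non-Archimedean and TSI. Fix a neighborhood basis of the identity consisting of open normal subgroups $H_n$. The set
\[ \{(z,a)\in Z\times L_1\mid\exists x\in X\ \ z\in Hf(x)\text{ and }a\in S_1(x)\} \]
is analytic, and it has countable sections because $f$ is a reduction. By theorems of Lusin and Novikov \cite[35.13, 18.10]{Kec95}, it is covered by the graphs of countably many Borel maps $\beta_j:Z\to L_1$. Let $\beta_{j,n}(z)$ be the generic value of $\beta_j(hz)$ for $h\in H_n$ if there is one, and a fixed default otherwise. This map is Borel and $H_n$-invariant. So
\[ f_{j,n}(x)=\big(\beta_{j,n}(hf(x))\big)_{hH_n\in H/H_n} \]
defines a Borel homomorphism from $E$ to the orbit equivalence relation of a shift action of the countable group $H/H_n$. Every $a\in S_1(x)$ is an entry of some $f_{j,n}(x)$. Indeed, the sets $\{h\mid\beta_j(hf(x))=a\}$ cover $H$, so one of them is comeager in a coset of some $H_n$.

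Identify the spaces $L_1^{H/H_n}$ with $\omega^\omega$, and choose $\alpha$ such that every $f_{j,n}$ is $\Delta^1_1(\alpha)$. Proposition \ref{pr:ergodic}, for this $\alpha$, applies to each map $u\mapsto f_{j,n}(x(u))$, extended by a constant where $x(u)$ is undefined. It follows that there is a countable set which contains $S_1(x(u))$ for generic $u\in\mcA^\omega$. This is absurd, since $u_1(0)\in S_1(x(u))$.

For (2), the Jankov--von Neumann theorem gives a $\sigma(\BSigma^1_1)$-measurable map $b_0$ such that $b_0(\alpha)$ is a branch of $T_\alpha$ for all $\alpha$. Let $\alpha(y)$ be the first coordinate of $\pi(y)$. There is a dense $G_\delta$ set $Y_0\subseteq Y$ on which both $\pi$ and $y\mapsto b_0(\alpha(y))$ are continuous. The restriction of $b_0$ to $\{\alpha(y)\mid y\in Y_0\}$ has an analytic graph, so by separation it extends to a Borel map $b:2^\omega\to\omega^\omega$. For $y\in Y_0$, consider the countably many functions
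\begin{equation}\label{eq:index}
k\mapsto\min\{n\mid x_{m+1}(i)(b(\alpha)\res k,n)=x_m(i')\}\qquad(m,i,i'\in\omega),
\end{equation}
where $\pi(y)=(\alpha,x_1,x_2,\ldots)$ and $x_0$ is a fixed enumeration of $\Lambda$. A generic $h\in\omega^\omega$ exceeds each of them infinitely often, and then $\pi(y)\in X_{b,h}$. So for some $h$ the set $\pi^{-1}[X_{b,h}]$ is comeager. Apply Lemma \ref{lm:branch}.

For (3), the map $b_0$ is universally measurable, so there is a Borel map $b$ with $b(\alpha)=b_0(\alpha)$ for almost every $(\alpha,x_1,\ldots)\in X$. By the Borel--Cantelli lemma, there is a single $h$ which almost surely eventually dominates each of the functions \eqref{eq:index}. Then $X_{b,h}$ is conull, and Lemma \ref{lm:branch} applies again.
\end{proof}

\intersectioncor

\begin{proof}
Take $X$ and $E$ from Theorem \ref{th:nodichotomy}. The group $S_\infty^\omega$ is non-Archimedean, and by part (1) no non-Archimedean TSI group classifies $E$. The relation $E_0^\omega$ is induced by the TSI group $\Lambda^\omega$. So by part (2) and Theorem \ref{th:obstruction}, no sheared space admits a continuous equivariant embedding into $X$. By Theorem \ref{th:dichotomy}, $E$ is classifiable by a TSI Polish group.
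\end{proof}

\end{document}
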